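\documentclass[12pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{corB}{Corollary B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}

\newcommand{\G}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\IW}{\mathcal{IW}}
\newcommand{\SW}{\mathcal{SW}}
\newcommand{\LW}{\mathcal{LW}}
\newcommand{\Mor}{\mathcal{S}}

\begin{document}

\title{Ideal Whitehead Graphs in $Out(F_r)$:\\ The Ageometric Classification in Each Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, for each $r\geq 3$, precisely which graphs are ideal Whitehead graphs of ageometric, fully irreducible $\phi\in Out(F_r)$. Every graph permitted by the index inequality occurs, apart from an explicit list of connected graphs with $2r-1$ vertices. The list has three members for $r=3$ and $\binom r2-1$ members for $r\geq 4$. This answers a question of Handel and Mosher in the ageometric case.

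We also prove that the ideal Whitehead graph of a parageometric outer automorphism has at least two vertices of valence one.
\end{abstract}

\section{Introduction}

Masur and Smillie \cite{ms93} showed that, with a few exceptions, every list of singularities allowed by the Poincar\'e--Hopf formula comes from a pseudo-Anosov homeomorphism. For a nongeometric fully irreducible $\phi\in Out(F_r)$, the role of the singularities is played by the \emph{ideal Whitehead graph} $\IW(\phi)$ of Handel and Mosher \cite{hm11}. Define the \emph{index} of a finite graph $\G$ by
$$i(\G)=\sum_{C}\Big(1-\frac{\#\{\text{vertices of }C\}}{2}\Big),$$
the sum being over the components $C$ of $\G$. Then $i(\IW(\phi))\geq 1-r$ \cite{gjll}. The inequality is strict when $\phi$ is \emph{ageometric} and is an equality when $\phi$ is \emph{parageometric}. Handel and Mosher asked which graphs occur as $\IW(\phi)$, and in particular whether each connected graph with $2r-1$ vertices does (see \cite{pI,pIII}).

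We answer this for ageometric $\phi$, in every rank and for every index. Call a graph \emph{achieved in rank $r$} if it is isomorphic to $\IW(\phi)$ for an ageometric, fully irreducible $\phi\in Out(F_r)$. A \emph{windmill} is a connected simplicial graph $\G$ with a vertex $c$, the \emph{hub}, such that each component of $\G-c$ has one or two vertices. These components are the \emph{blades}. We call the following graphs \emph{exceptional}:
\begin{itemize}
\item the windmills with at least four one-vertex blades;
\item the windmills that have exactly two one-vertex blades and contain a triangle;
\item the \emph{bull}, a triangle with a pendant edge attached at each of two of its vertices.
\end{itemize}

\begin{thmA}
Let $r\geq 3$. A nonempty finite simplicial graph $\G$ is achieved in rank $r$ if and only if
\begin{itemize}
\item[(I)] each component of $\G$ has at least three vertices,
\item[(II)] $i(\G)\geq \frac32-r$, and
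\item[(III)] $\G$ is not an exceptional graph with $2r-1$ vertices.
\end{itemize}
\end{thmA}

\begin{corB}
For $r\geq 4$, precisely $\binom r2-1$ of the connected simplicial graphs with $2r-1$ vertices are not achieved in rank $r$. For $r=3$, precisely three are not achieved.
\end{corB}

The closest earlier results are Pfaff's. She proved that the complete graph on $2r-1$ vertices is achieved in each rank $r\geq3$ \cite{pII}, that the star on $2r-1$ vertices is not \cite{pI}, and that eighteen of the twenty-one connected five-vertex graphs are achieved in rank three \cite{pIII}. In \cite{pIV} she gave connected examples with cut vertices in each rank. Coulbois and Lustig \cite{cl2} realized every index list with sum at least $\frac32-r$. That is, they prescribed the number of vertices of each component, but not its edges. The disjoint union of $2r-3$ triangles is achieved in \cite{akp}. Theorem~A contains these existence and nonexistence statements, and its proof does not use them.

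For the remaining index, $1-r$, we prove an obstruction.

\begin{thmC}
If $\phi\in Out(F_r)$ is parageometric and $r\geq3$, then $\IW(\phi)$ has at least two vertices of valence one.
\end{thmC}

Exceptional graphs have at least two vertices of valence one. So Theorems A and C settle the question of Handel and Mosher, with no ageometric hypothesis, for graphs with at most one such vertex: the ones that occur are precisely those satisfying (I) and (II). We do not determine which of the other graphs of index $1-r$ come from parageometrics.

To construct representatives, we fix $\G$ in advance and regard its vertices as gates. We then consider only maps that preserve the gates and take no turns other than the edges of $\G$. One edge of the underlying graph is left free to slide along the others. A single connectivity condition then gives both a positive transition matrix and all the required turns (Lemma~\ref{L:Mobile}). Periodic Nielsen paths are removed by twisting along two paths that fork (Lemma~\ref{L:Fork}). For the obstructions, we decompose a hypothetical representative into slides and examine the intermediate graphs.

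Several ingredients come from earlier work. Twisting along smooth paths and the Full Irreducibility Criterion are from \cite{pII}. Prescribed gate structures, long turns and legalizing maps are from Coulbois and Lustig \cite{cl1,cl2}, and Lemma~\ref{L:Legalizing} is a version of \cite[Proposition 7.1]{cl1}. Lemma~\ref{L:Decomposition} extends the ideal decompositions of \cite[Proposition 3.3]{pI} (see also \cite{p24}), and the proof of Proposition~\ref{P:Exceptional} uses a form of the birecurrency condition of \cite{pI}. The edge crossed only once in the proof of Theorem~C is the free edge of \cite{hm07}.

\section{Preliminary definitions and notation}\label{S:Prelim}

\noindent\textbf{Train track maps.}
We use train track (tt) representatives $g\colon\Gamma\to\Gamma$ in the sense of \cite{bh92}. An oriented edge $e$ is identified with its initial direction, $\bar e$ is its reverse, and $Dg$ is the direction map. Two directions at a vertex lie in the same \emph{gate} of $g$, and form an \emph{illegal} turn, if some $Dg^k$ identifies them. The $(E',E)$ entry of the \emph{transition matrix} $M(g)$ is the number of times $g(E)$ crosses $E'$ in either direction. The matrix is \emph{Perron--Frobenius (PF)} if it has a positive power. This holds whenever $g$ represents a fully irreducible.

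The \emph{local Whitehead graph} $\LW(g;v)$ has a vertex for each direction at $v$ and an edge for each turn at $v$ taken by some $g^k(E)$. The \emph{stable Whitehead graph} $\SW(g;v)$ is the subgraph spanned by the periodic directions. When $g$ represents a fully irreducible and $v$ is fixed, $\SW(g;v)$ is connected and has at least two vertices \cite{hm11}.

\medskip
\noindent\textbf{Periodic Nielsen paths and ideal Whitehead graphs.}
A \emph{periodic Nielsen path (pNp)} is a nontrivial reduced path $\rho$ with $g^k(\rho)\simeq\rho$ rel endpoints for some $k\geq1$. If $g$ is expanding and irreducible and has a pNp, then it has an indivisible one. An indivisible pNp has the form $\bar\alpha\beta$, where $\alpha$ and $\beta$ are nontrivial legal paths whose initial directions form a nondegenerate illegal turn, and where
\begin{equation}\label{E:iNp}
g^k(\alpha)=\tau\alpha,\qquad g^k(\beta)=\tau\beta
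\end{equation}
for some $k\geq 1$ and some path $\tau$ \cite[Lemma 3.4]{bh92}. A periodic point is \emph{principal} if it has at least three periodic directions or is an endpoint of a pNp. The map $g$ is \emph{rotationless} if the principal points, and the periodic directions at them, are fixed.

The next statement collects what we need from \cite{bf94,gjll,hm07} and \cite[Section 3]{hm11}. See also the summary in \cite[Section 2]{mp16}.

\begin{prop}\label{P:Known}
Let $\phi\in Out(F_r)$ be nongeometric and fully irreducible. Then $\IW(\phi)$ is a nonempty finite simplicial graph, each component has at least three vertices, and $\IW(\phi^k)=\IW(\phi)$ for $k\geq1$. Exactly one of the following holds.
\begin{enumerate}
\item $\phi$ is ageometric. Some power has a pNp-free tt representative, and $i(\IW(\phi))\geq\frac32-r$. For each rotationless pNp-free representative $g$ of a power, $\IW(\phi)$ is the disjoint union of the $\SW(g;v)$ over the principal vertices $v$.
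\item $\phi$ is parageometric, and $i(\IW(\phi))=1-r$. Some power has a rotationless tt representative $g$ with a unique indivisible pNp $\rho$, up to reversal. It satisfies \eqref{E:iNp} with $k=1$, and its endpoints are distinct. Subdivide so that they are vertices. Then $\IW(\phi)$ is obtained from the disjoint union of the $\SW(g;v)$, over the principal vertices $v$, by identifying the initial direction of $\rho$ with that of $\bar\rho$.
\end{enumerate}
\end{prop}

\begin{prop}[Full Irreducibility Criterion, {\cite[Proposition 4.1]{pII}}]\label{P:FIC}
A pNp-free tt map with PF transition matrix and connected local Whitehead graphs represents a fully irreducible outer automorphism.
\end{prop}

\noindent\textbf{Tracks and morphisms.}
Let $\G$ be a finite simplicial graph without isolated vertices. We write $V$ for its vertex set and $u\sim v$ for adjacency in $\G$.

\begin{df}
Let $X$ be a finite graph with vertex set $V$, possibly with loops and multiple edges. Form $\Gamma_X$ from $X$ by identifying two vertices whenever they lie in the same component of $\G$. We call $X$ a \emph{$\G$-track} if it has no isolated vertices and $\Gamma_X$ is connected. The elements of $V$ are the \emph{gates}. An oriented edge $e$ has an initial gate $o(e)$ and a terminal gate $t(e)$, and we say that the direction $e$ \emph{lies in} $o(e)$.
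\end{df}

The \emph{excess} of $X$ is $2\#\{\text{edges of }X\}-\#V$. By an Euler characteristic count, $\Gamma_X$ has rank $r$ if and only if the excess equals
$$\epsilon(\G,r):=2\,(i(\G)+r-1).$$
Note that $\epsilon(\G,r)\equiv\#V \pmod 2$, and that (II) of Theorem~A says $\epsilon(\G,r)\geq1$. In a track of excess one, a single gate, the \emph{apex}, contains two directions, and every other gate contains one. In particular, no two edges of such a track have the same pair of ends.

An edge path $e_1e_2\dots$ in $\Gamma_X$ is \emph{legal} if $t(e_j)\neq o(e_{j+1})$ for each $j$. It is \emph{smooth} if $t(e_j)\sim o(e_{j+1})$ for each $j$, and then it \emph{uses} the edges $\{t(e_j),o(e_{j+1})\}$ of $\G$. For a \emph{closed smooth path} the indices are read cyclically. Smooth paths are legal, and legal paths are reduced.

\begin{df}
A \emph{morphism} $g\colon X\to X'$ of $\G$-tracks is a homotopy equivalence $\Gamma_X\to\Gamma_{X'}$ that fixes the vertices and sends each edge $e$ to a nontrivial smooth path with initial gate $o(e)$ and terminal gate $t(e)$. It \emph{uses} the edges of $\G$ that are used by the paths $g(e)$. We write $\Mor(X)$ for the monoid of morphisms $X\to X$.
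\end{df}

Morphisms send legal paths to legal paths and smooth paths to smooth paths. They are onto, since $\Gamma_{X'}$ has no vertex of valence one. Hence a composition uses precisely the edges used by its factors, and its transition matrix is the product of theirs.

\medskip
\noindent\textbf{Long turns.}
A \emph{long turn} is a pair $\omega=(\alpha,\beta)$ of infinite legal rays in $\Gamma_X$ with the same initial vertex and different initial edges. It is \emph{illegal} if $o(\alpha)=o(\beta)$ and \emph{legal} otherwise. Each finite legal path extends to a legal ray, since each vertex has at least two gates.

For a morphism $g$, the rays $g(\alpha)$ and $g(\beta)$ are distinct, because $g$ is a homotopy equivalence. Deleting their common initial segment leaves a long turn $g_*\omega$. We have $(g\circ h)_*=g_*h_*$, and $g_*$ sends legal long turns to legal ones. We say that $g$ \emph{legalizes} $\omega$ if $g_*\omega$ is legal.

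\section{Compositions of slides}

\begin{df}
Let $e$ be an oriented edge of a $\G$-track $X'$. Let $\gamma$ be a nontrivial smooth path that crosses neither $e$ nor $\bar e$ and has $t(\gamma)\sim o(e)$. Form $X$ from $X'$ by moving the initial end of $e$ to $o(\gamma)$. If $X$ has no isolated vertices, then the map $e\mapsto\gamma e$, fixing the other edges, is a morphism $X\to X'$, with homotopy inverse $e\mapsto\bar\gamma e$. We call it a \emph{slide} of $e$. It is \emph{elementary} if $\gamma$ is a single edge. It is a \emph{twist} if $o(\gamma)=o(e)$, in which case $X=X'$.
\end{df}

We identify the edges of $X$ with those of $X'$ in the evident way. The transition matrix of a slide is then entrywise at least the identity matrix.

\subsection{Mobile edges}

A set $B$ of oriented edges is \emph{transitive} if, for all $f,f'\in B$, some smooth path of length at least two, with all edges in $B$, starts with $f$ and ends with $f'$.

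\begin{lem}\label{L:Mobile}
Let $e$ be an oriented edge of a $\G$-track $X$. Let $B$ be a transitive set containing neither $e$ nor $\bar e$, and containing at least one orientation of every other edge. Suppose that $o(e)=o(f_1)$ and $t(e)\sim o(f_0)$ for some $f_0,f_1\in B$. Then:
\begin{itemize}
\item[(a)] some element of $\Mor(X)$ has positive transition matrix;
\item[(b)] each edge of $\G$ of the form $\{t(f),o(f')\}$ or $\{t(e),o(f')\}$, with $f,f'\in B$, is used by an element of $\Mor(X)$;
\item[(c)] each edge other than $e$ has an orientation $f\in B$ for which there is a smooth path $e\delta f$ with $\delta$ crossing neither $f$ nor $\bar f$ ($\delta$ may be trivial).
\end{itemize}
\end{lem}

\begin{proof}
For (c), take a smooth path in $B$ that starts with $f_0$ and crosses the given edge. Stop it at the first crossing, and call the result $\delta f$.

For $f\in B$, let $X_f$ be $X$ with the initial end of $e$ moved to $o(f)$. Each $X_f$ is a track, and $X_{f_1}=X$. A smooth path $\gamma f$ in $B$, with $\gamma$ starting with $f'$, gives a slide $e\mapsto\gamma e$ from $X_{f'}$ to $X_f$. By transitivity there are thus slides $X\to X_f$ and $X_f\to X$. So every twist of every $X_f$ is a factor of a composition of slides lying in $\Mor(X)$. We apply this to three kinds of twists.

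First, choose a smooth path $\gamma f_1$ in $B$ that starts with $f_1$, such that $\gamma$ crosses every member of $B$ and contains every smooth path $ff'$ with $f,f'\in B$. The twist $e\mapsto\gamma e$ of $X$ maps $e$ over every edge and uses all edges of the first form in (b). Second, if $t(e)\sim o(f')$, then the twist $f'\mapsto ef'$ of $X_{f'}$ uses $\{t(e),o(f')\}$. This proves (b). Third, with $f$ and $\delta$ as in (c), the twist $f\mapsto e\delta f$ of $X_f$ maps $f$ over $e$.

Let $h\in\Mor(X)$ be a composition of slides having all these twists as factors. Then $M(h)$ is entrywise at least the matrix of each factor. So $h$ maps $e$ over every edge and every edge over $e$, and $M(h^2)$ is positive.
\end{proof}

\subsection{Decomposing a representative}

\begin{lem}\label{L:Decomposition}
Let $g\colon\Gamma\to\Gamma$ be a tt representative of a fully irreducible element of $Out(F_r)$, with $r\geq3$. Let $P$ be a set of fixed vertices at which all periodic directions are fixed. Suppose that $\HH=\bigsqcup_{v\in P}\SW(g;v)$ has index $\frac32-r$. Then there is a periodic sequence
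$$X_0\xrightarrow{\sigma_0}X_1\xrightarrow{\sigma_1}X_2\xrightarrow{\sigma_2}\cdots$$
of elementary slides between $\HH$-tracks of excess one, with the following properties.
\begin{itemize}
\item[(a)] No $X_k$ has a loop.
\item[(b)] The composition $g_k\in\Mor(X_k)$ over one period has PF transition matrix and uses every edge of $\HH$. In particular, every edge of $X_k$ is eventually slid.
\item[(c)] Suppose $\bar\alpha\beta$ is an indivisible pNp with endpoints in $P$ and satisfying \eqref{E:iNp} for $g$ itself. Let $z_1,z_2$ be the initial directions of $\bar\alpha,\bar\beta$. Then there is a periodic sequence of pairs $(\alpha_k,\beta_k)$ of smooth paths in $X_k$ that start with the two directions at the apex and have terminal gates $z_1,z_2$. The pair $(\alpha_{k+1},\beta_{k+1})$ is obtained from $(\sigma_k(\alpha_k),\sigma_k(\beta_k))$ by deleting the common initial segment.
\end{itemize}
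\end{lem}

\begin{proof}
Metrize $\Gamma$ so that $g$ stretches every edge by the same factor $\lambda>1$. Subdivide and factor $g$ into Stallings folds \cite{s83}, then repeat the factorization. This gives a periodic sequence of folds $\Gamma=\Gamma^0\to\Gamma^1\to\cdots$. We metrize the $\Gamma^s$ so that the folds are isometric on edges. Each period divides the volume by $\lambda$, so the volumes tend to zero.

The set $P$ embeds in each $\Gamma^s$. Define the \emph{gate} of a direction at a point of $P\subset\Gamma^s$ to be the fixed direction of $g$ to which it is eventually mapped. Folds preserve gates, and each vertex of $\HH$ is the gate of some direction in $\Gamma^s$. By a \emph{natural edge} we mean an arc of $\Gamma^s$ between consecutive points that lie in $P$ or have valence at least three.

Call a subpath of the image in $\Gamma^s$ of some $g^j(E)$ a \emph{leaf segment}. A turn crossed by a leaf segment is never folded, and if the turn is at a point of $P$, then its gates are adjacent in $\HH$. Since $M(g)$ is PF, every direction belongs to a turn crossed by a leaf segment, and every natural edge is a leaf segment. In particular, $\Gamma^s$ has no point of valence one.

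Summing valence minus two over $\Gamma^s$ gives $2r-2$. Summing the number of gates minus two over $P$ gives $-2i(\HH)=2r-3$. So each $\Gamma^s$ is of one of two types.
\begin{itemize}
\item \emph{Type 1.} All branch points lie in $P$, one gate contains two directions, and the others contain one. Then $\Gamma^s=\Gamma_X$ for an $\HH$-track $X$ of excess one, and the next fold is at the apex.
\item \emph{Type 2.} Each gate contains one direction, and there is a single branch point $y\notin P$, of valence three. The next fold is at $y$.
\end{itemize}
A graph of type 2 has $r+\#P\geq4$ natural edges, so one of them is not incident to $y$. This edge is unaffected for as long as the graphs remain of type 2. Since the volumes tend to zero, type 1 occurs infinitely often. Let $X_0,X_1,\dots$ be the tracks at these stages. They form a periodic sequence.

Let $e,f$ be the directions at the apex of $X_k$. If the first fold exhausts neither edge, it creates a point $y$. Two of the three turns at $y$ are crossed by the images of $e$ and $f$, which are leaf segments. So the next fold continues to identify $e$ with $f$, and this goes on until $y$ reaches $P$. If $f=\bar e$, then $y$ could never reach $P$. This proves (a). The edges $e$ and $f$ cannot be exhausted simultaneously, as this would identify two points of $P$ or kill a loop. So the shorter one, say $f$, is identified with a proper initial segment of $e$. The resulting map $\sigma_k$ is $e\mapsto fe$. The path $fe$ is a leaf segment, hence smooth, so $\sigma_k$ is an elementary slide.

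Let $q\colon\Gamma_{X_k}\to\Gamma$ and $p\colon\Gamma\to\Gamma_{X_k}$ be the compositions of folds with $g_k=p\circ q$ and $g=q\circ p$. Then $g_k^{j+1}=p\circ g^j\circ q$, with no cancellation in the images of edges. For large $j$, the $g^j$-image of each edge crosses every edge of $\Gamma$ and every turn given by an edge of $\HH$. This proves (b).

For (c), note that $\alpha$ is a terminal segment of the $g^j$-image of its last edge for large $j$. So $\alpha$ is a leaf segment, and likewise $\beta$. Define $\alpha_k,\beta_k$ by mapping $\alpha,\beta$ to $X_k$ and deleting the common initial segment. At the end of each period of folds we recover $(\alpha,\beta)$. So the sequence is periodic, both paths are nontrivial, and their initial turn is eventually folded. This turn is therefore the one at the apex.
\end{proof}

\section{Nielsen path prevention and an achievability criterion}

We first legalize long turns one at a time, and then all at once.

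\begin{df}
Two directions $d,d'$ in the same gate of $X$ are \emph{forked} if, after possibly interchanging them, there are twists $d\mapsto\gamma_1d$ and $d\mapsto\gamma_2d$ such that both $\gamma_i$ start with $d'$, and the second edges of $\gamma_1d$ and $\gamma_2d$ lie in different gates.
\end{df}

\begin{lem}\label{L:Fork}
If $d,d'$ are forked, then each long turn $(d\alpha,d'\beta)$ is legalized by a twist.
\end{lem}

\begin{proof}
Choose $i$ so that the second edge of $\gamma_id$ does not lie in the gate $o(\beta)$, and let $k$ be the twist $d\mapsto\gamma_id$. Then $k(d'\beta)=d'k(\beta)$, and $k(\beta)$ starts in $o(\beta)$. So the two image rays have only $d'$ in common, and then continue in different gates.
\end{proof}

\begin{lem}\label{L:Legalizing}
Suppose that some $h\in\Mor(X)$ sends each edge to a path of length at least two, and that each long turn is legalized by some element of $\Mor(X)$. Then a single element of $\Mor(X)$ legalizes every long turn.
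\end{lem}

\begin{proof}
Put two long turns in the same \emph{$D$-class} if corresponding rays agree in their first $D$ edges. These classes define a compact topology on the set of long turns. For fixed $k\in\Mor(X)$, the length of the segment deleted in forming $k_*\omega$, and the legality of $k_*\omega$, are locally constant in $\omega$.

By compactness, there are a finite set $K\subset\Mor(X)$ and a $D\geq1$ such that each $D$-class is legalized by a single member of $K$. Replace each $k\in K$ by $h\circ k$, so that each member of $K$ at least doubles the lengths of legal paths. Then increase $D$ so that it bounds the length of the deleted segment for all $k\in K$ and all $\omega$.

For $k\in K$, the $D$-class of $\omega$ determines the first $2D$ edges of both image rays, and hence the $D$-class of $k_*\omega$. So $K$ acts on the finite set of $D$-classes. Legal classes go to legal classes, and each illegal class is sent to a legal one by some member of $K$. Thus, if the image of a product of members of $K$ contains an illegal class, one more factor reduces the number of illegal classes in the image. After finitely many steps none is left.
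\end{proof}

\begin{prop}[Achievability Criterion]\label{P:Criterion}
Let each component of $\G$ have at least three vertices, and let $X$ be a $\G$-track of excess $\epsilon(\G,r)$, with $r\geq3$. Suppose that
\begin{itemize}
\item[(A1)] some element of $\Mor(X)$ has positive transition matrix,
\item[(A2)] each edge of $\G$ is used by some element of $\Mor(X)$, and
\item[(A3)] each long turn is legalized by some element of $\Mor(X)$.
\end{itemize}
Then $\G$ is achieved in rank $r$.
\end{prop}

\begin{proof}
Choose $h,u,k\in\Mor(X)$ so that $M(h)$ is positive, $u$ uses every edge of $\G$, and $k$ legalizes every long turn (Lemma~\ref{L:Legalizing}). Then $g=k\circ h\circ u$ has all three properties. Each $g^j(e)$ is smooth, so $g$ is a tt map on $\Gamma_X$. After marking $\Gamma_X$, it represents some $\phi\in Out(F_r)$.

If two directions in one gate had different images under $Dg$, then $g$ would not legalize a long turn starting with them. So $Dg$ is constant on each gate. The gates of $g$ are therefore the gates of $X$, and each contains a unique periodic direction, which is fixed. Every turn taken by a $g^j(e)$ joins gates adjacent in $\G$. Conversely, each edge of $\G$ is used by some $g(e)$, and then $g^2(e)$ takes the corresponding turn between fixed directions. Hence $\bigsqcup_v\SW(g;v)\cong\G$.

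Suppose $g$ had a pNp. Take $\alpha,\beta$ as in \eqref{E:iNp} and extend them to legal rays. Some power of $g$ sends this long turn to one with the same illegal initial turn. This contradicts the choice of $k$, so $g$ is pNp-free.

Next we show that the local Whitehead graphs are connected. Form $\widehat\Gamma$ from $\Gamma_X$ by splitting each vertex $v$ into one vertex for each component of $\LW(g;v)$. Each path $g(e)$ lifts to $\widehat\Gamma$. The images of the edges at $v$ start with vertices of the connected graph $\SW(g;v)$, so the lifts fit together, and $g$ factors through $\widehat\Gamma$. Now $\widehat\Gamma$ is connected, since $M(g)$ is positive, and has rank at least $r$, since $g$ is onto on $\pi_1$. It has the same edges as $\Gamma_X$, so no vertex was split.

By Proposition~\ref{P:FIC}, $\phi$ is fully irreducible. Since $g$ is pNp-free, $\phi$ is ageometric. Every vertex is principal, so $\IW(\phi)\cong\G$ by Proposition~\ref{P:Known}.
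\end{proof}

\section{Unachieved graphs}

In this section $X_k$, $\sigma_k$ and $g_k$ are as in Lemma~\ref{L:Decomposition}. When we write $\sigma_k\colon e\mapsto fe$, the directions $e$ and $f$ are those at the apex of $X_k$. The apex of $X_{k+1}$ is the new initial gate $a$ of $e$, and $\sigma_k$ uses the single edge $\{t(f),a\}$.

\subsection{The exceptional graphs}

\begin{prop}\label{P:Exceptional}
For $r\geq3$, no exceptional graph with $2r-1$ vertices is achieved in rank $r$.
\end{prop}

\begin{proof}
Suppose such a graph $\G$ is achieved. Apply Lemma~\ref{L:Decomposition} to a rotationless pNp-free representative, with $P$ its unique principal vertex, so that $\HH=\G$.

Each $X_k$ carries a closed smooth path $\eta$ using every edge of $\G$. Indeed, some $g_k^j(E)$ crosses $E$ three times, hence twice in the same direction. This gives a closed smooth path. Its image under a high power of $g_k$ uses every edge of $\G$.

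\medskip
\noindent\emph{Windmills.}
Let $c$ be the hub and $s$ a one-vertex blade. Some $\sigma_k$ uses $\{c,s\}$. Then either $s$ is the apex of $X_{k+1}$, or an edge of $X_k$ joins $s$ to the apex of $X_k$. Let $X$ be the track in question.

Let $N$ be the graph on $V$ whose edges are those of $X$ together with those of $\G-c$. In $N$, the hub and the one-vertex blades have valence one and the other vertices have valence two, except that the valence of the apex is larger by one. Let $K$ be the component of $N$ containing $c$, and let $j$ be the number of one-vertex blades in $K$. If $K$ does not contain the apex, then $2\chi(K)=j+1$. If it does, then it contains $s$, and $2\chi(K)=j\geq1$. In both cases $\chi(K)>0$. So $K$ is a tree and $j\leq2$.

After reversing and cyclically permuting $\eta$, we may assume that it starts in the gate $c$. We claim that each edge of $\eta$ lies in $K$ and points away from $c$. This holds for any edge with initial gate $c$. Suppose it holds for $E$, and that the next edge $E'$ has $o(E')\neq c$. Since also $t(E)\neq c$, an edge of $\G-c$ joins $t(E)$ to $o(E')$. Then $E$, this edge, and $E'$ form a reduced path in the tree $K$, so $E'$ also points away from $c$. This proves the claim.

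No edge of $\eta$ ends at $c$, yet $\eta$ uses each edge $\{c,v\}$ of $\G$. So each neighbor $v$ of $c$ is the terminal gate of an edge of $\eta$. Thus $v\in K$, and the geodesic in $K$ from $c$ to $v$ ends with an edge of $X$. It follows that $\G$ has at most two one-vertex blades. Moreover, if a two-vertex blade lies in $K$, then the geodesic to one of its vertices ends with the edge of that blade. So its two vertices are not both adjacent to $c$, and $\G$ has no triangle. Hence $\G$ is not exceptional, a contradiction.

\medskip
\noindent\emph{The bull.}
Let $u,v,z$ span the triangle, with pendant vertices $s\sim u$ and $s'\sim v$. Fix $k$. Let $x_{ab}>0$ be the number of times $\eta$ uses $\{a,b\}$, and let $n(a)=\sum_{b\sim a}x_{ab}$. Then $n(a)$ is also the sum, over the directions in the gate $a$, of the number of times $\eta$ crosses the corresponding edge. We have
\begin{align}
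n(u)+n(v)-n(s)-n(s')-n(z)&=2x_{uv}>0,\label{E:Bull1}\\
n(v)+n(s)+n(z)-n(u)-n(s')&=2x_{vz}>0.\label{E:Bull2}
\end{align}
By \eqref{E:Bull1}, some edge of $X_k$ has both ends in $\{u,v\}$. It is not a loop. So every $X_k$ has a unique edge joining $u$ to $v$.

This edge is eventually slid. By symmetry, we may assume $\sigma_k\colon e\mapsto fe$, where $e$ runs from $u$ to $v$ in $X_k$. The other edges do not move, so $e$ must also run from $u$ to $v$ in $X_{k+1}$. Hence $t(f)\sim u$, and since $t(f)\neq v$, we have $t(f)\in\{s,z\}$. The third edge of $X_k$ joins $s'$ to the other member of $\{s,z\}$. So each edge of $X_k$ joins $\{u,s'\}$ to $\{v,s,z\}$. Then the left side of \eqref{E:Bull2} is zero, a contradiction.
\end{proof}

\subsection{Parageometric outer automorphisms}

\begin{proof}[Proof of Theorem C]
Take $g$ and $\rho=\bar\alpha\beta$ as in Proposition~\ref{P:Known}(2), and let $P$ be the set of principal vertices. Then $\IW(\phi)$ is obtained from $\HH=\bigsqcup_{v\in P}\SW(g;v)$ by identifying vertices $z_1,z_2$ in different components. So $i(\HH)=(1-r)+\frac12$, and Lemma~\ref{L:Decomposition} applies. Call a vertex of $\HH$ \emph{free} if it has valence one and is neither $z_1$ nor $z_2$. It suffices to find two free vertices.

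Let $U_k$ be the set of edges of $\HH$ used by $\alpha_k$ or $\beta_k$. Let $m_k(E)$ be the total number of times these two paths cross the edge $E$, in either direction. Suppose $\sigma_k\colon e\mapsto fe$ and, by symmetry, that $\alpha_k=e\alpha'$ and $\beta_k=f\beta'$. No $\sigma_k$-image of an edge starts with $e$. So exactly $f$ is deleted, and
$$\alpha_{k+1}=e\,\sigma_k(\alpha'),\qquad \beta_{k+1}=\sigma_k(\beta').$$

We draw two conclusions. First, $\beta'$ starts in the gate that is the apex of $X_{k+1}$. So the edge of $\HH$ used by $\sigma_k$ is already used by $\beta_k$, and hence $U_{k+1}\subseteq U_k$. By periodicity $U_k$ is independent of $k$, and by Lemma~\ref{L:Decomposition}(b) it contains every edge of $\HH$. Second,
\begin{equation}\label{E:Mult}
m_{k+1}(f)=m_k(f)+m_k(e)-2,\qquad m_{k+1}(E)=m_k(E)\ \text{ for the other edges }E.
\end{equation}
So the vectors $\mu_k=(m_k(E)-2)_E$ satisfy $\mu_{k+1}=M(\sigma_k)\mu_k$, and $\mu_k$ is fixed by $M(g_k)$. This matrix is PF with leading eigenvalue greater than one. Therefore $\mu_k$ is zero or has a negative entry.

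For a gate $v$, let $\nu_k(v)$ be the number of times $\alpha_k$ and $\beta_k$ use edges of $\HH$ incident to $v$. By the first conclusion, $\nu_k(v)$ is at least the valence of $v$ in $\HH$, which is at least one. Counting ends of edges gives
\begin{equation}\label{E:Count}
\sum_{o(d)=v}m_k(d)=\nu_k(v)+[\,v\in\{z_1,z_2\}\,]+2\,[\,v\text{ is the apex of }X_k\,],
\end{equation}
where a bracket is $1$ if its condition holds and $0$ otherwise. Sum \eqref{E:Count} over the component of $\HH$ containing $z_1$. The $\nu_k(v)$ have even sum, so the total is odd. Hence $\mu_k\neq0$, and some edge $E$ of $X_k$ has $m_k(E)\leq1$. By \eqref{E:Count}, any end of $E$ other than the apex is a free vertex. Since $E$ is not a loop, it has such an end, and $m_k(E)=1$.

Suppose there were only one free vertex $w$. Then, for every $k$, the gate $w$ is not the apex, and the unique edge $E$ at $w$ joins $w$ to the apex and has $m_k(E)=1$. The end of $E$ at $w$ never moves, so $E$ is the same edge for all $k$. Some other edge is eventually slid, say $\sigma_k\colon e\mapsto fe$ with $e\neq E^{\pm1}$. Then $f$ is $E$, since $E$ has an end at the apex. So $m_k(f)=m_{k+1}(f)=1$, and \eqref{E:Mult} gives $m_k(e)=2$. At the apex of $X_k$, the left side of \eqref{E:Count} is therefore $3$. This makes the apex a second free vertex, a contradiction.
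\end{proof}

\section{Achieving all other graphs}

Throughout this section $r\geq3$, each component of $\G$ has at least three vertices, and $\epsilon=\epsilon(\G,r)\geq1$. One construction covers most graphs.

\begin{prop}\label{P:General}
$\G$ is achieved in rank $r$ in each of the following cases:
\begin{enumerate}
\item $\epsilon\geq2$;
\item $\epsilon=1$ and $\G$ contains two disjoint paths with three vertices each;
\item $\epsilon=1$ and $\G$ contains a cycle of length four.
\end{enumerate}
\end{prop}

\begin{proof}
We build a track in three steps.

\emph{Step 1.} Choose distinct vertices $s\sim c\sim s'$, and start with an edge $p$ from $s$ to $s'$ and an edge $\ell$ from $c$ to a gate $c'$, as follows.
\begin{itemize}
\item In case (1), take $c'=c$, so that $\ell$ is a loop.
\item In case (2), choose the two disjoint paths to be $s\sim c\sim s'$ and $u\sim c'\sim u'$. Add a third edge $q$ from $u$ to $u'$.
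\item In case (3), choose the cycle to be $c,s,c',s'$.
\end{itemize}
In cases (1) and (3), each of $\ell,\bar\ell$ can be followed smoothly by each of $p,\bar p$, and conversely. In case (2), $\ell$ can be followed by $q$ or $\bar q$, these by $\bar\ell$, this by $p$ or $\bar p$, and these by $\ell$. So in each case the set of all oriented edges is transitive.

\emph{Step 2.} Choose a maximal matching $x_1\sim y_1,\dots,x_m\sim y_m$ among the vertices of $\G$ not yet occupied by an edge. Replace $p$ by edges from $s$ to $x_1$, from $y_1$ to $x_2$, \dots, from $y_m$ to $s'$. They form a smooth path from $s$ to $s'$, which we still call $p$. The set of all oriented edges remains transitive.

Let $Z$ be the set of vertices still unoccupied. By maximality, no two of them are adjacent in $\G$, so each has an occupied neighbor. Join the vertices of $Z$ in pairs by new edges, leaving one vertex $w$ over if $\#Z$ is odd. Both ends of each new edge are adjacent in $\G$ to previously occupied gates, so transitivity is again preserved.

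\emph{Step 3.} In cases (2) and (3), $\#V$ is odd and Step 1 occupied an even number of vertices, so $\#Z$ is odd. Add an edge $e$ from $c$ to $w$. The resulting track $X$ has excess one.

In case (1), Step 1 occupied three vertices. If $\epsilon$ is even, then $\#Z$ is odd. Add an edge $e$ from $c$ to $w$, which makes the excess two. If $\epsilon$ is odd, then $\#Z$ is even. Add a loop $e$ at $c$, which makes the excess three. In either situation, add further loops at $c$ until the excess is $\epsilon$, and call the result $X$.

\medskip
Let $B$ consist of all oriented edges other than $e$ and $\bar e$. It is transitive, since the further loops behave as $\ell$ does. We have $o(e)=o(\ell)$, and every gate except possibly $t(e)$ is the initial gate of a member of $B$, and the terminal gate of one. So $\Gamma_X$ is connected, and Lemma~\ref{L:Mobile} gives (A1) and (A2).

It remains to check (A3). Only the gate $c$ contains more than one direction. In case (2), its two directions $e,\ell$ are forked by the twists $e\mapsto\ell q\bar\ell p\,e$ and $e\mapsto\ell\bar q\bar\ell p\,e$. In case (3), they are forked by $e\mapsto\ell p\,e$ and $e\mapsto\ell\bar p\,e$. So Lemma~\ref{L:Fork} applies.

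In case (1), first let $d,d'$ be directions in $c$ belonging to different edges. At least one of them, say $d'$, is a loop. So they are forked by $d\mapsto d'p\,d$ and $d\mapsto d'\bar p\,d$. Now consider a long turn starting with the two ends $d,\bar d$ of a loop. After possibly replacing $d$ by $\bar d$, there is a twist $d\mapsto\gamma d$. Indeed, we can take $\gamma=\ell p$ if the loop is $e$, and $\gamma=e\delta$ from Lemma~\ref{L:Mobile}(c) otherwise. This twist sends the long turn to one starting with $\bar d$ and the first edge of $\gamma$. These belong to different edges, so a second twist legalizes it.

Proposition~\ref{P:Criterion} now completes the proof.
\end{proof}

\begin{lem}\label{L:Remaining}
If $\G$ falls under none of the cases of Proposition~\ref{P:General}, then it has $2r-1$ vertices and is a windmill, the bull, or the pentagon.
\end{lem}

\begin{proof}
We have $\epsilon=1$. Each component contains a three-vertex path, so $\G$ is connected, and hence has $n=2r-1$ vertices. Take a spanning tree $T$ and a vertex $c$ such that each component of $T-c$ has at most $n/2$ vertices. Call these components branches. The complement in $T$ of any union of branches is connected.

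Suppose $n\geq7$. A branch with at least three vertices would give two disjoint three-vertex paths, one in the branch and one in its complement. So each branch has at most two vertices. If a component of $\G-c$ had at least three vertices, then by adding adjacent branches one at a time we would find a union of branches, connected in $\G$, with three or four vertices. Its complement would have at least three vertices, again a contradiction. So $\G$ is a windmill.

Suppose $n=5$. If $\G$ is a tree, it is a windmill with hub $c$. If it has a cycle of length five, it is the pentagon, as a chord would create a cycle of length four. Otherwise $\G$ has a triangle, and each of the two other vertices has at most one neighbor in the triangle. If they are attached to different vertices of the triangle, then they are not adjacent, and $\G$ is the bull. If not, $\G$ is a windmill.
\end{proof}

\begin{prop}\label{P:Windmills}
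Each windmill with $2r-1$ vertices that is not exceptional is achieved in rank $r$.
\end{prop}

\begin{proof}
Let $y_0=c$ be the hub, and let $\{x_j,y_j\}$, for $1\leq j\leq m$, be the two-vertex blades. The number of one-vertex blades is even, so there are three cases. In each we give a track of excess one, with edges $e$ and $f_j$. The $f_j$ form a closed smooth path, so the set $B$ of the $f_j$ is transitive, and Lemma~\ref{L:Mobile} applies. We then check (A2), and check that the two directions at the apex are forked. Lemma~\ref{L:Fork} and Proposition~\ref{P:Criterion} do the rest.

\emph{Case 1: $\G$ is a tree with two one-vertex blades.} Call them $x_{m+1}$ and $w$. Here $m\geq1$. Label so that $x_j\sim c$ for all $j$. Let $f_j$ run from $y_j$ to $x_{j+1}$ for $0\leq j\leq m$, and let $e$ run from $c$ to $w$. The closed smooth path is $f_0\cdots f_m$. Every edge of $\G$ has one of the forms in Lemma~\ref{L:Mobile}(b). The directions $e,f_0$ are forked by $e\mapsto f_0e$ and $e\mapsto f_0\cdots f_me$.

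\emph{Case 2: $\G$ is a tree with no one-vertex blades.} Here $m\geq2$. Label so that $x_j\sim c$ for all $j$. Let $f_j$ run from $x_j$ to $y_{j-1}$ for $1\leq j\leq m$, and let $e$ run from $x_1$ to $y_m$. The closed smooth path is $f_m\cdots f_1$. Again every edge of $\G$ has one of the forms in Lemma~\ref{L:Mobile}(b). The directions $e,f_1$ are forked by $e\mapsto f_1e$ and $e\mapsto f_1f_2e$.

\emph{Case 3: $\G$ has a triangle and no one-vertex blades.} Here $m\geq2$. Label so that $x_m$, $y_m$ and $y_1$ are adjacent to $c$. Let $f_j$ run from $y_j$ to $x_{j+1}$ for $0\leq j\leq m-1$, and let $e$ run from $c$ to $y_m$. The closed smooth path is $f_0\cdots f_{m-1}$. Lemma~\ref{L:Mobile}(b) accounts for the edges $\{x_j,y_j\}$ with $j<m$ and for all edges of the form $\{x_j,c\}$. For each $j\geq1$ with $y_j\sim c$ there is a twist
$$f_0\mapsto e\,\bar f_{m-1}\cdots\bar f_j\,f_0,$$
which for $j=m$ means $f_0\mapsto ef_0$. It uses $\{y_j,c\}$, and for $j=1$ it also uses $\{x_m,y_m\}$. So (A2) holds. The twists for $j=1$ and $j=m$ show that $f_0,e$ are forked.
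\end{proof}

The last case is also covered by \cite{pIII}. We give a short direct proof.

\begin{lem}\label{L:Pentagon}
The pentagon is achieved in rank three.
\end{lem}

\begin{proof}
Take $V=\mathbb Z/5$, with $j\sim j+1$. Let $X$ have edges $a$ from $0$ to $2$, $b$ from $0$ to $3$, and $f$ from $1$ to $4$. The homotopy equivalence
$$\sigma\colon\quad a\mapsto\bar f,\qquad b\mapsto\bar fa,\qquad f\mapsto b$$
sends edges to smooth paths and lowers each gate by one. So it acts on long turns, and $\sigma^5\in\Mor(X)$. Its transition matrix is PF, and $\sigma^j(b)$ uses the edge $\{2-j,1-j\}$. So a high power of $\sigma^5$ gives (A1) and (A2).

Regard long turns as unordered pairs, and let $\omega$ be illegal, with rays starting with $a$ and $b$. Computing one step at a time, we find:
\begin{itemize}
\item if $\sigma_*\omega$ is illegal, then $\omega=\{af\alpha,\ b\beta\}$ and $\sigma_*\omega=\{a\sigma(\beta),\ b\sigma(\alpha)\}$;
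\item if $\sigma_*^2\omega$ is illegal, then also $\beta=\bar a\beta'$ and $\sigma_*^2\omega=\{a\sigma^2(\alpha),\ b\sigma^2(\beta')\}$;
\item if $\sigma_*^3\omega$ is illegal, then also $\sigma^2(\alpha)$ starts with $f$, so $\alpha$ starts with $\bar b$.
\end{itemize}
Thus, if $\sigma^3_*\omega$ is illegal, the ray of $\omega$ starting with $a$ starts with $af\bar b$. The corresponding ray of $\sigma_*^2\omega$ then starts with $a\sigma^2(\bar b)=afb$. So $\sigma^3$ legalizes $\sigma_*^2\omega$. Hence $\sigma^5$ legalizes every long turn, and Proposition~\ref{P:Criterion} applies.
\end{proof}

\begin{proof}[Proof of Theorem A]
Conditions (I) and (II) are necessary by Proposition~\ref{P:Known}, and (III) is necessary by Proposition~\ref{P:Exceptional}. Conversely, suppose $\G$ satisfies (I)--(III). By Lemma~\ref{L:Remaining}, it is covered by Proposition~\ref{P:General}, Proposition~\ref{P:Windmills} or Lemma~\ref{L:Pentagon}.
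\end{proof}

\begin{proof}[Proof of Corollary B]
A windmill with $2r-1\geq5$ vertices has a unique hub. It is determined by the number $2a$ of one-vertex blades and the numbers $b$ and $d$ of two-vertex blades joined to the hub by one edge and by two edges, respectively. These satisfy $a+b+d=r-1$. There are $\binom{r-1}2$ triples with $a\geq2$, and $r-2$ with $a=1$ and $d\geq1$. The total is $\binom r2-1$. The bull adds one more graph when $r=3$.
\end{proof}

\end{document}
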